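\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\Ascr}{\mathscr{A}}
\newcommand{\Dscr}{\mathscr{D}}
\newcommand{\Mscr}{\mathscr{M}}
\newcommand{\Nscr}{\mathscr{N}}
\newcommand{\Xscr}{\mathscr{X}}
\newcommand{\Zscr}{\mathscr{Z}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\zero}{\operatorname{div}}

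\begin{document}

\title[Subvarieties of adjoint hypersurfaces]{Subvarieties of very general adjoint hypersurfaces and of their complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety of dimension $n$, let $L$ be an ample line bundle on $X$, and let $Y$ be a very general member of $|K_X+mL|$. We prove that if $m\geq 200n$, then every subvariety of $Y$ is of general type and every subvariety of $X\setminus Y$ is of logarithmic general type. This extends theorems of Ein and of Pacienza--Rousseau to arbitrary polarized manifolds, with a bound of Fujita type. More precisely, the (logarithmic) canonical class of each of these subvarieties dominates $(\sqrt m-14\sqrt n)^2L$, and the leading term of this coefficient is optimal.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $X$ be a smooth complex projective variety of dimension $n\geq2$, and let $Y\subset X$ be a very general member of a linear system. Suppose first that $X=\PP^n$ and that $Y$ has degree $d$. If $d\geq 2n$, then all subvarieties of $Y$ are of general type, by Clemens \cite{Cl} and Ein \cite{E1,E2}. If $d\geq 2n+1$, then all subvarieties of $\PP^n\setminus Y$ are of logarithmic general type, by Pacienza--Rousseau \cite{PR}. In view of the conjectures of Lang and Vojta, these are the algebraic forms of the two parts of Kobayashi's conjecture on generic hypersurfaces.

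We ask for the same conclusions on an arbitrary $X$ with an arbitrary ample line bundle $L$, under a condition that involves only $n$. As in Fujita's conjecture, the natural linear systems are then the adjoint systems $|K_X+mL|$. For curves in $Y$, the problem was posed by Moraga--Yeong \cite{MY}, who conjectured that $Y$ is algebraically hyperbolic in the sense of Demailly when $m=3n+1$. Here we treat subvarieties of every dimension, both in $Y$ and in its complement.

Let $Z\subset X$ be a subvariety. A \emph{logarithmic model} of $Z$ with respect to $Y$ consists of a projective resolution $\nu\colon Z'\to Z$ and a simple normal crossing divisor $\Delta$ on $Z'$, where
\[
\Delta=0\quad\text{if $Z\subset Y$},\qquad
\Delta=(\nu^*Y)_{\mathrm{red}}\quad\text{if $Z\not\subset Y$}.
\]
The divisor $K_{Z'}+\Delta$ is big exactly when $Z$ is of general type in the first case, and when $Z\setminus Y$ is of logarithmic general type in the second.

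The main result is the following.

\begin{Theorem}
\label{thm:main}
Let $X$ be a smooth complex projective variety of dimension $n\geq2$, let $L$ be an ample line bundle on $X$, and let $m\geq200n$ be an integer. Let $N$ be a line bundle such that $N-K_X-mL$ is nef, for example $N=K_X+mL$. Let $Y\in|N|$ be very general. Then, for every subvariety $Z\subset X$ of positive dimension and every logarithmic model $(\nu\colon Z'\to Z,\ \Delta)$, the class
\[
K_{Z'}+\Delta-\bigl(\sqrt m-14\sqrt n\bigr)^2\,\nu^*L
\]
is pseudo-effective.
\end{Theorem}

\begin{Corollary}
\label{cor:main}
Let $X$, $L$, $m$ and $Y$ be as in Theorem~\textup{\ref{thm:main}}.
\begin{enumerate}
\item Every subvariety of $Y$ is of general type.
\item Every subvariety of $X\setminus Y$ is of logarithmic general type.
\item If $h\colon C\to X$ is a nonconstant morphism from a smooth projective curve and $h(C)\not\subset Y$, then
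\[
2g(C)-2+\#h^{-1}(Y)\geq\bigl(\sqrt m-14\sqrt n\bigr)^2\deg h^*L .
\]
\end{enumerate}
\end{Corollary}

For $(X,L)=(\PP^n,\OO(1))$ and $N=K_X+mL$, a general line shows that the coefficient in Theorem~\ref{thm:main} cannot exceed $m-n-3$. Thus its leading term $m$ is optimal, and so is the linear order of the condition on $m$.

There is a large literature on subvarieties of very general hypersurfaces. Voisin \cite{Vo} sharpened the variational method of Clemens and Ein, and Chen \cite{Ch} studied curves in complements. Ein \cite{E2} and Chiantini--Lopez--Ran \cite{CLR} allow a general ambient variety, and Brotbek \cite{Br} and Brotbek--Deng \cite{BD} prove Kobayashi hyperbolicity of the hypersurface and of its complement. These results concern high multiples of a bundle that already has many sections, and their proofs multiply those sections together. For adjoint systems, hyperbolicity has been obtained for special classes of $X$ or $L$: see \cite{MY} for toric varieties, Kwon--Seo \cite{KS} for spherical varieties, Caucci \cite{Ca} for abelian varieties, and Ito--Moraga--Raychaudhury--Yeong \cite{IMRY} for nef tangent bundles and for very ample $L$. In Theorem~\ref{thm:main} there is no hypothesis on $X$, and $L$ may have no sections.

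The multiplication of sections is replaced by the following inequality. It bounds from below the degree of any scroll of dimension at most $n$ that contains a given curve in the image of $X$ under $|N|$. Scrolls were used for genus bounds by Coskun--Riedl \cite{CR}.

\begin{Theorem}
\label{thm:scroll}
Let $X$, $L$, $m$ and $N$ be as in Theorem~\textup{\ref{thm:main}}, and put $V:=H^0(X,N)$. Let $w\colon C\to X$ be a nonconstant morphism from a smooth projective curve. Suppose that the evaluation map factors as
\[
V\otimes\OO_C\twoheadrightarrow E\xrightarrow{\ \psi\ }w^*N,
\]
where $E$ is a vector bundle of rank at most $n$. Then
\[
\deg E\geq\Bigl(\bigl(\sqrt m-11\sqrt n\bigr)^2-5n\Bigr)\deg w^*L .
\]
\end{Theorem}

The genus of $C$ does not appear here. This is what allows us to apply the inequality to arbitrary moving curves on a subvariety of higher dimension.

We have not tried to optimize the constant $200$, and our argument does not reach the value $3n+1$ proposed in \cite{MY} for curves. Nor do we prove that $Y$ or $X\setminus Y$ is Kobayashi hyperbolic.

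We now outline the proof and the contents of the sections. Section~\ref{sec:prelim} collects the results on log canonical centers and direct images that we quote. In Section~\ref{sec:nonvanishing}, we adapt the method of Angehrn--Siu \cite{AS} and Helmke \cite{He} for cutting down log canonical centers. The linear dependence on $n$ comes from Han's multiplicity estimate \cite{Ha}. In Section~\ref{sec:scroll}, we prove Theorem~\ref{thm:scroll}. If $\deg E$ is small, then there is a small finite set $S\subset C$ such that $\psi$ kills every subsheaf of $E$ that is not too negative and on which $\psi$ vanishes along $S$. On the other hand, we construct a $\QQ$-divisor on $X\times C$ that is klt at the generic point of the graph of $w$, but not at the points of the graph over $S$. The adjoint sections in its multiplier ideal give a subsheaf of $E$ that contradicts the choice of $S$. In Section~\ref{sec:subvarieties}, we deduce Theorem~\ref{thm:main} by the variational method.

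\subsection*{Notation and conventions}
We work over $\mathbb C$. Varieties are irreducible and reduced, and subvarieties are closed. Points are closed unless they are called generic. We write tensor products of line bundles additively. A property holds for a \emph{very general} point if it holds outside a countable union of proper Zariski closed subsets. The symbols $X$, $n$, $L$, $m$, $N$ and $V$ keep the meaning that they have in Theorems~\ref{thm:main} and~\ref{thm:scroll}.

\section{Preliminaries}
\label{sec:prelim}

For multiplier ideals $\JJ(D)$ and the Nadel vanishing theorem, we refer to \cite[Chapter~9]{La}. In \S\S\ref{subsec:centers}--\ref{subsec:adjunction}, $T$ is a smooth variety and $D$ is an effective $\QQ$-divisor on $T$.

\subsection{Log canonical centers}
\label{subsec:centers}
For a divisorial valuation $v$ on $T$, let $A_D(v)$ be its log discrepancy with respect to $(T,D)$. If $A_D(v)\leq0$, we call the center of $v$ a \emph{non-klt center} of $D$.

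Suppose that $D$ is log canonical (lc) at a point $p$. If $D$ is not klt at $p$, then one of the finitely many lc centers through $p$ is contained in all the others, and it is normal at $p$ (see \cite[Theorem~9.1]{Fu}). We call it the \emph{minimal center} at $p$. If $D$ is klt at $p$, the minimal center is $T$ by convention. The \emph{deficit} of $D$ at $p$ is the log canonical threshold of the maximal ideal:
\[
\df_p(D):=\min\left\{\frac{A_D(v)}{v(\mfrak_p)}\ \middle|\ \text{$v$ has center $p$}\right\}\in\QQ_{\geq0}.
\]
It is zero if and only if $\{p\}$ is an lc center.

\subsection{Multiplicities of minimal centers}

\begin{Proposition}
\label{prop:han}
Suppose that $D$ is lc at $p$, with minimal center $W$ of dimension $\delta>0$. Then $0<\df_p(D)\leq\delta$. If a real number $\alpha>0$ satisfies
\[
\delta-\df_p(D)\leq2\alpha\qquad\text{and}\qquad \alpha+\dim T-\delta\leq n,
\]
then $\mult_pW<(3n/\alpha)^{\alpha}$.
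\end{Proposition}

\begin{proof}
This is clear if $W=T$. Otherwise, \cite[Theorem~1.4]{Ha} gives the first assertion and the estimate
\[
\mult_pW\leq\frac{(a+c)^{a+c}}{a^ac^c},\qquad
a=\frac{\delta-\df_p(D)}2,\quad c=\operatorname{edim}\OO_{W,p}-\delta,
\]
where $0^0=1$. The right-hand side is nondecreasing in $a$ and in $c$, so we may replace $a$ by $\alpha$ and $c$ by $\dim T-\delta$. It is then at most $\bigl(e(\alpha+c)/\alpha\bigr)^\alpha$, and $e<3$.
\end{proof}

\subsection{Inversion of adjunction}
\label{subsec:adjunction}

\begin{Proposition}
\label{prop:restriction}
Suppose that $D$ is lc at $p$, with minimal center $W$. Let $G_1$ and $G_2$ be effective $\QQ$-divisors near $p$ whose supports do not contain $W$, and assume that $G_1|_W=G_2|_W$. Then $D+G_1$ is lc at $p$ if and only if $D+G_2$ is lc at $p$.
\end{Proposition}

\begin{proof}
We may assume that $W\neq T$ and that $W$ is normal. By inversion of adjunction \cite[Theorems~1.1 and~1.2]{FH}, the pair $(T,D+G_i)$ is lc at $p$ if and only if its discriminant $b$-divisor on the lc center $W$ has coefficients at most $1$ over a neighborhood of $p$. By its definition through thresholds on the lc places over $W$, this $b$-divisor is the sum of the discriminant of $(T,D)$ and the pull-back of $G_i|_W$.
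\end{proof}

\subsection{Direct images}
We need the following form of the semipositivity theorem, which goes back to Viehweg \cite{Vi}.

\begin{Proposition}
\label{prop:semipositive}
Let $q\colon\Xscr\to C$ be a surjective morphism from a smooth projective variety to a smooth projective curve. Let $M$ be a line bundle and $D$ an effective $\QQ$-divisor on $\Xscr$, with $M-D$ ample. Then every quotient bundle of
$q_*\bigl(\OO(K_{\Xscr/C}+M)\otimes\JJ(D)\bigr)$ has nonnegative degree.
\end{Proposition}

\begin{proof}
The bundle $M$ has a singular hermitian metric with semipositive curvature and multiplier ideal $\JJ(D)$. By \cite{PT} and \cite[Theorem~21.1]{HPS}, the direct image has a singular hermitian metric with semipositive curvature. So does the determinant of each of its quotient bundles.
\end{proof}

\section{Cutting down centers and non-vanishing}
\label{sec:nonvanishing}

The first lemma is Helmke's inductive step (see \cite{He} and \cite[Proposition~3.2]{GL}), applied at several points at once.

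\begin{Lemma}
\label{lem:cut}
Let $T$ be a smooth projective variety, let $D$ be an effective $\QQ$-divisor, and let $P\subset T$ be a nonempty finite set. Assume that $D$ is lc at all points of $P$, with the same minimal center $W$ of dimension $\delta>0$. Let $A$ be an ample $\RR$-divisor such that
\[
A^\delta\cdot W>\sum_{p\in P}\mult_pW .
\]
Then there is an effective $\QQ$-divisor $G$ with the following properties.
\begin{enumerate}
\item The support of $G$ does not contain $W$, and $A-G$ is ample.
\item If $p\in P$, $s\in\QQ_{\geq0}$ and $D+sG$ is lc at $p$, then
$\df_p(D+sG)\leq\df_p(D)-s$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Choose an ample $\QQ$-divisor $A'$ that satisfies the same inequality and for which $A-A'$ is ample. Let $k$ be large and divisible. Then $h^0(W,kA')$ exceeds the sum of the lengths of the rings $\OO_{W,p}/\mfrak_p^k\OO_{W,p}$ for $p\in P$, and all sections of $kA'$ on $W$ extend to $T$. Hence there is a section $g$ of $kA'$ that is nonzero on $W$ and whose germ at each $p\in P$ lies in $\mfrak_p^k+I_W$. The divisor $G:=\frac1k\zero(g)$ satisfies (1). Near each $p\in P$ there is an effective $\QQ$-divisor $G'$ with $\mult_pG'\geq1$ and $G'|_W=G|_W$.

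Suppose that $D+sG$ is lc at $p$, and put $u:=\df_p(D+sG)$. Let $H$ be the average of sufficiently many general smooth hypersurfaces through $p$. Its support does not contain $W$, and $D+sG+uH$ is lc at $p$. By Proposition~\ref{prop:restriction}, so is $D+sG'+uH$. For every $v$ with center $p$, we therefore have
\[
A_D(v)\geq s\,v(G')+u\,v(H)\geq(s+u)\,v(\mfrak_p).
\]
This proves (2).
\end{proof}

We will add up the divisors given by Lemma~\ref{lem:cut} as follows. Suppose that finitely many real numbers satisfy
\begin{equation}
\label{eqn:chain}
0<s_j\leq t_j\leq\delta_j\leq\delta,\qquad t_{j+1}\leq t_j-s_j .
\end{equation}
The intervals $(t_j-s_j,t_j]$ are then disjoint and contained in $(0,\delta]$. Thus every positive nonincreasing function $x$ on $(0,\delta]$ satisfies
\begin{equation}
\label{eqn:sum}
\sum_js_j\,x(\delta_j)\leq\int_0^\delta x(u)\,du .
\end{equation}

The next proposition is a version of Han's freeness theorem \cite{Ha} with a multiplier ideal and a cruder constant.

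\begin{Proposition}
\label{prop:nonvanishing}
Let $D$ be an effective $\QQ$-divisor on $X$ that is klt at a point $p$. Assume that $N-K_X-D-5nL$ is nef. Then some element of $H^0(X,N\otimes\JJ(D))$ does not vanish at $p$.
\end{Proposition}

\begin{proof}
Put $D_0:=D$. Suppose that $D_j$ is lc at $p$, with minimal center $W_j$ of dimension $\delta_j>0$. Proposition~\ref{prop:han} with $\alpha=\delta_j/2$ gives $\mult_pW_j<(6n/\delta_j)^{\delta_j/2}$. Since $L^{\delta_j}\cdot W_j\geq1$, we may apply Lemma~\ref{lem:cut} with $A=(6n/\delta_j)^{1/2}L$. Let $G_j$ be the resulting divisor, and let $s_j>0$ be the largest number for which $D_{j+1}:=D_j+s_jG_j$ is lc at $p$. The new minimal center lies in $W_j$ and in the support of $G_j$, so its dimension is smaller. The numbers $t_j:=\df_p(D_j)$ satisfy \eqref{eqn:chain}.

After finitely many steps, the minimal center is $\{p\}$. Put $G:=\sum s_jG_j$. Since
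\[
\int_0^n(6n/u)^{1/2}\,du=2\sqrt6\,n<5n,
\]
the class $5nL-G$ is ample by \eqref{eqn:sum}.

For rational numbers $0<\varepsilon\ll\varepsilon'\ll1$, let $\JJ$ be the multiplier ideal of the divisor $D+(1-\varepsilon)G$ together with $\mfrak_p^{\varepsilon'}$. This divisor is klt at $p$, and $\{p\}$ is an lc center of $D+G$. It follows that $p$ is an isolated point of the subscheme defined by $\JJ$. Nadel vanishing gives $H^1(X,N\otimes\JJ)=0$. Hence $N$ has a section that is nonzero at $p$ and lies in $\JJ$ on $X\setminus\{p\}$. Since $\JJ\subset\JJ(D)$ and $\JJ(D)$ is trivial at $p$, this section lies in $\JJ(D)$ everywhere.
\end{proof}

Taking $D=0$, we see that $N$ is basepoint free. In particular, a general member of $|N|$ is smooth.

\section{Degrees of scrolls}
\label{sec:scroll}

This section proves Theorem~\ref{thm:scroll}. Let $w\colon C\to X$ and $\psi\colon E\to w^*N$ be as in its statement. We set
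\[
\ell:=\deg w^*L>0,\qquad \Xscr:=X\times C .
\]
Let $q\colon\Xscr\to C$ be the projection, let $F$ be a fiber of $q$, and let $\Gamma\subset\Xscr$ be the graph of $w$, with generic point $\eta$. For $S\subset C$, we write $\Gamma_S:=\Gamma\cap q^{-1}(S)$. Line bundles on $X$ and their pull-backs to $\Xscr$ are denoted by the same letters.

\subsection*{Blocking sets}
Fix a positive integer $a$. For a coherent sheaf $Q$ on $C$, put $\deg_aQ:=\deg Q+a\rk Q$. We call a vector bundle \emph{$a$-positive} if $\deg_aQ>0$ for each of its nonzero quotient sheaves $Q$. Equivalently, all its Harder--Narasimhan slopes are greater than $-a$.

\begin{Definition}
A finite set $S\subset C$ is \emph{blocking} if every $a$-positive subsheaf $E'\subset E$ with $\psi(E')\subset w^*N(-S)$ satisfies $\psi(E')=0$.
\end{Definition}

\begin{Lemma}
\label{lem:blocking}
Let $b\geq\deg E+a\rk E$ be an integer. Then every nonempty Zariski open subset $U\subset C$ contains a blocking set with $b$ elements.
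\end{Lemma}

\begin{proof}
For a vector bundle $B$ on $C$, let $B^+$ be the part of its Harder--Narasimhan filtration with slopes greater than $-a$. It is the largest $a$-positive subsheaf of $B$. We also set
\[
\Phi(B):=\max\{\deg_aB'\mid B'\subset B\}\in\mathbb Z_{\geq0}.
\]
Any subsheaf $B'$ that attains this maximum contains $B^+$. Indeed, $(B'+B^+)/B'$ is a quotient of $B^+$, and if it were nonzero we would have $\deg_a(B'+B^+)>\deg_aB'$.

Since $E$ is globally generated, its subsheaves have degree at most $\deg E$. Thus $\Phi(E)\leq b$. We choose distinct points $c_1,\dots,c_b\in U$ one at a time, and we put
\[
E_j:=\psi^{-1}\bigl(w^*N(-c_1-\dots-c_j)\bigr).
\]
If $\psi(E_j^+)=0$, then $c_{j+1}$ is any new point. Otherwise we choose it so that $E_j^+\to w^*N$ is surjective at $c_{j+1}$. In this second case $E_{j+1}$ does not contain $E_j^+$, and hence $\Phi(E_{j+1})\leq\Phi(E_j)-1$.

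Suppose that $\psi(E_b^+)\neq0$. The sheaves $E_j^+$ decrease with $j$, so the second case occurred at every step, and $\Phi(E_b)\leq0$. This contradicts $\deg_aE_b^+>0$. Therefore $\psi(E_b^+)=0$, which means that $\{c_1,\dots,c_b\}$ is blocking.
\end{proof}

\subsection*{A divisor on $X\times C$}

\begin{Proposition}
\label{prop:divisor}
Let $b$ be a positive integer, and let $\tau\geq1$ be a real number. Let $\mathcal S$ be a family of $b$-element subsets of $C$ such that every nonempty Zariski open subset of $C$ contains a member of $\mathcal S$. Then there exist $S\in\mathcal S$ and an effective $\QQ$-divisor $D$ on $\Xscr$ with the following properties.
\begin{enumerate}
\item $D$ is klt at $\eta$, and it is not klt at any point of $\Gamma_S$.
\item The class $\bigl(121\tau n+\frac b\ell\bigr)L+\frac b{\tau n}F-D$ is ample.
\end{enumerate}
\end{Proposition}

\begin{proof}
We construct an increasing sequence of divisors $D_0=0,D_1,\dots$, all lc at $\eta$. Let $W_j$ be the minimal center of $D_j$ at a general point of $\Gamma$. It contains $\Gamma$, and we write its dimension as $d_j+1$, where $0\leq d_j\leq n$.

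We call a point $p\in\Gamma$ \emph{settled} for $D_j$ if it lies on a non-klt center of $D_j$ that does not contain $\Gamma$. A settled point stays settled when the divisor increases, and a general point of $\Gamma$ is not settled. If $p$ is not settled, then $D_j$ is lc at $p$ and its minimal center at $p$ is $W_j$.

\medskip
{\bf Step 1. The points.}\quad
At stage $j$ we work with a set $S_j\in\mathcal S$. As long as $d_j\geq4$, we use one and the same arbitrary member of $\mathcal S$. At each stage with $d_j\leq3$, we choose $S_j$ afresh, so that every $p\in\Gamma_{S_j}$ satisfies the following conditions:
\begin{itemize}
\item $p$ is not settled for $D_j$;
\item the sum of $D_j$ and the fiber of $q$ through $p$ is lc at $p$, so that $\df_p(D_j)\geq1$;
\item if $d_j\leq1$, then $W_j$ is smooth at $p$.
\end{itemize}
Each condition excludes only finitely many points of $\Gamma$. For the second, this follows from generic smoothness on a log resolution. For the third, it holds because $W_j$ is normal at $\eta$ and $\Gamma$ has codimension at most one in $W_j$.

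Let $P_j$ be the set of points of $\Gamma_{S_j}$ that are not settled for $D_j$. We stop the construction as soon as all points of $\Gamma_{S_j}$ are settled for $D_{j+1}$. Thus $P_j\neq\emptyset$ at every stage that is carried out.

Let $p\in P_j$ and $d=d_j$. We apply Proposition~\ref{prop:han} with $\alpha=d/2$ if $d=2,3$, and with $\alpha=(d+1)/2$ if $d\geq4$. This gives
\begin{equation}
\label{eqn:mult}
\mult_pW_j\ \begin{cases}
=1&(d=0,1),\\
<(6n/d)^{d/2}&(d=2,3),\\
<\bigl(6n/(d+1)\bigr)^{(d+1)/2}&(d\geq4).
\end{cases}
\end{equation}

\medskip
{\bf Step 2. The ample classes.}\quad
For $u>0$, consider the nonincreasing functions
\[
x(u):=2\,(6n/u)^{7/8},\qquad y(u):=\frac{2^{1-\max\{u,5\}}}{n}.
\]
For $d\geq4$, we put $x_d:=x(d+1)$ and $y_d:=y(d+1)=2^{-d}/n$. For $d=1,2,3$, we put
\[
x_1:=7n,\quad x_2:=5n,\quad x_3:=3n,\qquad y_d:=\frac1{6n(d+1)}.
\]
We define ample classes on $\Xscr$ by
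\[
A_0:=\frac b\ell L+\frac b{20\tau n}F,\qquad
A_d:=\tau x_dL+\frac{b\,y_d}\tau F\quad(d\geq1).
\]
We claim that, for $d=d_j$,
\begin{equation}
\label{eqn:volume}
A_d^{d+1}\cdot W_j>\sum_{p\in P_j}\mult_pW_j .
\end{equation}
If $d=0$, then $W_j=\Gamma$ and $A_0\cdot\Gamma>b$. Let $d\geq1$. Since $W_j$ dominates $C$, we have $L^d\cdot F\cdot W_j\geq1$. As $L$ is nef and $\tau\geq1$, it follows that
\[
A_d^{d+1}\cdot W_j\geq b\,(d+1)\,x_d^d\,y_d .
\]
For $d=1,2,3$, the number $(d+1)x_d^dy_d$ equals $7/6$, $25n/6$ and $9n^2/2$, respectively. These exceed $1$, $3n$ and $(2n)^{3/2}$. For $d\geq4$, put $R:=6n/(d+1)>1$. Then
\[
(d+1)\,x_d^d\,y_d=6R^{7d/8-1}\geq R^{(d+1)/2}.
\]
In each case, \eqref{eqn:volume} follows from \eqref{eqn:mult}.

\medskip
{\bf Step 3. The induction.}\quad
By \eqref{eqn:volume}, Lemma~\ref{lem:cut} applies to $D_j$, $P_j$ and $A_{d_j}$. Let $G_j$ be the resulting divisor, and put
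\[
t_j:=\max_{p\in P_j}\df_p(D_j).
\]
We have $0<t_j\leq d_j+1$ by Proposition~\ref{prop:han}. Let $s_j$ be the largest number in $[0,t_j]$ for which $D_{j+1}:=D_j+s_jG_j$ is lc at $\eta$. It is rational, and it is positive because the support of $G_j$ does not contain $W_j$.

If $s_j=t_j$, then at each $p\in P_j$ the divisor $D_{j+1}$ either is not lc or has deficit zero. All points of $\Gamma_{S_j}$ are then settled, and we stop. If $s_j<t_j$, then $D_{j+1}$ has an lc center that contains $\Gamma$ and lies in the support of $G_j$. In this case $W_{j+1}\subsetneq W_j$. The construction therefore stops after finitely many stages, and each value of $d_j$ occurs at most once.

\medskip
{\bf Step 4. The total class.}\quad
The stages with $d_j\geq4$ use the same set $S_j$. By Lemma~\ref{lem:cut}(2), they satisfy \eqref{eqn:chain} with $\delta_j=d_j+1$. Such stages exist only if $n\geq4$, and \eqref{eqn:sum} then gives
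\begin{align*}
\sum_{d_j\geq4}s_jx_{d_j}&\leq16\,(6n)^{7/8}(n+1)^{1/8}<80n,\\
\sum_{d_j\geq4}s_jy_{d_j}&\leq\frac1{16n}\Bigl(5+\frac1{\log2}\Bigr)<\frac{0.41}n .
\end{align*}
For the other stages we use only $s_j\leq d_j+1$. This gives
\[
\sum_{1\leq d_j\leq3}s_jx_{d_j}\leq(14+15+12)n=41n,\qquad
\sum_{1\leq d_j\leq3}s_jy_{d_j}\leq\frac1{2n},
\]
and a stage with $d_j=0$ contributes at most $A_0$. Let $D'=\sum s_jG_j$ be the final divisor, and let $S$ be the last set used. Each $A_{d_j}-G_j$ is ample, and $0.41+0.5+0.05<1$. Hence $D'$ satisfies (2).

Every point of $\Gamma_S$ lies on a non-klt center of $D'$ that does not contain $\Gamma$. Choose one such center for each point, and choose an effective divisor $H$ that contains these centers but does not contain $\Gamma$. For rational numbers $0<\varepsilon\ll\varepsilon'\ll1$, the divisor $D:=(1-\varepsilon)D'+\varepsilon'H$ satisfies (1) and (2).
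\end{proof}

\subsection*{Proof of Theorem~\ref{thm:scroll}}
We put
\[
\tau:=\frac{\sqrt m}{11\sqrt n}>1,\qquad
\beta:=m-5n-121\tau n=m-5n-11\sqrt{mn}>0 .
\]
Since $(1-1/\tau)\beta\geq(\sqrt m-11\sqrt n)^2-5n$, it is enough to show that $\deg E\geq(1-1/\tau)\beta\ell$.

Suppose that this fails. Pulling back to a finite cover of $C$ multiplies both $\deg E$ and $\ell$ by the degree of the cover. We may therefore assume that
\[
\deg E+2n\leq(1-1/\tau)\beta\ell .
\]
We set
\[
a:=\Bigl\lceil\frac{\beta\ell}{\tau n}\Bigr\rceil+1,\qquad b:=\deg E+na .
\]
Then $b\leq\deg E+\beta\ell/\tau+2n\leq\beta\ell$, and consequently
\begin{equation}
\label{eqn:budget}
121\tau n+\frac b\ell\leq m-5n,\qquad \frac b{\tau n}\leq a-1 .
\end{equation}

By Lemma~\ref{lem:blocking}, we may apply Proposition~\ref{prop:divisor} to the family of blocking sets with $b$ elements. We obtain a blocking set $S$ and a divisor $D$. By \eqref{eqn:budget}, the class
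\begin{equation}
\label{eqn:ample}
N-K_X+(a-1)F-D-5nL
\end{equation}
is ample. Consider
\[
\Mscr:=q_*\bigl(N\otimes\JJ(D)\bigr)\subset V\otimes\OO_C,
\]
and let $E'$ be the image of $\Mscr$ in $E$. It has three properties.

First, $E'$ is $a$-positive. Indeed, Proposition~\ref{prop:semipositive} with $M=N-K_X+(a-1)F$ shows that every quotient bundle of $\Mscr$, and hence of $E'$, has slope at least $-(a-1)$.

Second, $\psi(E')\subset w^*N(-S)$. Indeed, the map $\Mscr\to w^*N$ is restriction to $\Gamma$, and $\JJ(D)$ vanishes at each point of $\Gamma_S$.

Third, $\psi(E')\neq0$. To see this, take a general point $c\in C$, and let $D_c$ be the restriction of $D$ to $X\times\{c\}$. By generic restriction of multiplier ideals \cite[Theorem~9.5.35]{La} and generic base change, the fiber of $\Mscr$ at $c$ is $H^0(X,N\otimes\JJ(D_c))$, and $D_c$ is klt at $w(c)$. By \eqref{eqn:ample}, the class $N-K_X-D_c-5nL$ is ample. Proposition~\ref{prop:nonvanishing} gives an element of this fiber that does not vanish at $w(c)$.

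These three properties contradict the fact that $S$ is blocking. \qed

\section{Subvarieties of the hypersurface and of its complement}
\label{sec:subvarieties}

We now combine Theorem~\ref{thm:scroll} with the variational method of \cite{Cl,E1,Vo} and its logarithmic form \cite{PR}. Put $\kappa:=(\sqrt m-14\sqrt n)^2$. Since $\sqrt m>14\sqrt n$, we have $\kappa>0$ and
\begin{equation}
\label{eqn:kappa}
\bigl(\sqrt m-11\sqrt n\bigr)^2-\kappa=3\sqrt n\,\bigl(2\sqrt m-25\sqrt n\bigr)>9n>5n+(n+1).
\end{equation}

\subsection*{Dominant families}
Let $B$ be a smooth variety with a morphism $\sigma\colon B\to V$. Let $\pi\colon\Zscr\to B$ be a smooth projective morphism with connected fibers of positive dimension. Let $f\colon\Zscr\to X$ be a morphism that maps every fiber of $\pi$ birationally onto its image. We have a section $\mathbf s$ of $f^*N$ whose value at $z$ is the value of $\sigma(\pi(z))$ at $f(z)$. We call these data a \emph{family of logarithmic models} if one of the following holds.
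\begin{enumerate}
\item[(i)] The section $\mathbf s$ is zero. We then put $\Dscr:=0$.
\item[(ii)] The section $\mathbf s$ is nonzero on each fiber, and $\Dscr:=\zero(\mathbf s)_{\mathrm{red}}$ has simple normal crossings relative to $B$.
\end{enumerate}

\begin{Proposition}
\label{prop:family}
If $\sigma$ is dominant, then $K_{\Zscr_b}+\Dscr_b-\kappa f^*L|_{\Zscr_b}$ is pseudo-effective for every $b\in B$.
\end{Proposition}

\begin{proof}
By semicontinuity, a class that is pseudo-effective on the general fiber is pseudo-effective on every fiber. Pseudo-effectivity is also preserved by birational push-forward. We may therefore shrink $B$ and replace $\Zscr$ by a higher log resolution.

Let $\mu\colon W\to X$ be a projective resolution of the closure of $f(\Zscr)$. We may assume that $f=\mu\circ g$ for a dominant morphism $g\colon\Zscr\to W$. By Kawamata--Viehweg vanishing, $h^0(W,K_W+j\mu^*L)$ is given for $j\geq1$ by a nonzero polynomial in $j$ of degree at most $n$. Thus we may fix an effective divisor
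\[
R\in|K_W+j\mu^*L|\qquad\text{with}\quad 1\leq j\leq n+1 .
\]
Take a general point $b\in B$, and write $Z:=\Zscr_b$, $\Delta:=\Dscr_b$ and $s:=\sigma(b)$. The map $d\sigma\colon T_bB\to V$ is surjective. There is a dense open subset $U\subset Z\setminus\Delta$ such that $g$ is smooth at the points of $U$, the map $f|_U$ is an immersion, and $g(U)\cap R=\emptyset$. We have an exact sequence
\[
0\to T_Z(-\log\Delta)\to T_\Zscr(-\log\Dscr)|_Z\xrightarrow{\ \pi_*\ }T_bB\otimes\OO_Z\to0 .
\]

We define a vector bundle $\Ascr$ on $Z$ and two maps
\[
T_\Zscr(-\log\Dscr)|_Z\xrightarrow{\ \gamma\ }\Ascr\xrightarrow{\ \varphi\ }f^*N|_Z .
\]

\smallskip
{\bf Case (i).}\quad
We put $\Ascr:=g^*T_W|_Z$, $\gamma(\theta):=g_*\theta$ and $\varphi(\xi):=-\xi(\mu^*s)$. The last expression does not depend on a local trivialization of $N$, because $\mu^*s$ vanishes on $g(Z)$.

\smallskip
{\bf Case (ii).}\quad
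Let $\Ascr$ be the pull-back to $Z$ of the bundle of differential operators of order at most one on $\mu^*N$. It is an extension of $g^*T_W|_Z$ by $\OO_Z$. In a local trivialization of $N$, we write its sections as pairs $(\xi,h)$, and we put
\[
\gamma(\theta):=\bigl(g_*\theta,\,-\theta(\mathbf s)/\mathbf s\bigr),\qquad
\varphi(\xi,h):=-\xi(\mu^*s)-h\,f^*s .
\]
Both maps are globally defined. The first is given by the logarithmic connection on $f^*N$ for which $\mathbf s$ is flat, and the second applies an operator to $-\mu^*s$.

\smallskip
In both cases $\det\Ascr=-g^*K_W|_Z$ and $\rk\Ascr\leq n+1$. Since $\mathbf s=f^*s$ on $Z$, we have in both cases
\begin{equation}
\label{eqn:derivative}
\varphi(\gamma(\theta))=\theta(\mathbf s-f^*s)=f^*\bigl(d\sigma(\pi_*\theta)\bigr).
\end{equation}
Over $U$, the map $\gamma$ embeds $T_Z(-\log\Delta)$ in $\Ascr$. Also over $U$, the bundle $\Ascr$ is generated by the image of $\gamma$, together with the global section $(0,1)$ in Case~(ii).

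Let $C$ be the normalization of a complete irreducible curve in $Z$ that meets $U$. The induced morphism $w\colon C\to X$ is nonconstant. Let $\Nscr$ be the cokernel of
\[
T_Z(-\log\Delta)|_C\hookrightarrow\Ascr|_C
\]
modulo its torsion. Then $\rk\Nscr\leq n$, and
\begin{equation}
\label{eqn:normal}
\deg\Nscr\leq(K_Z+\Delta-g^*K_W)\cdot C\leq(K_Z+\Delta)\cdot C+(n+1)\deg w^*L .
\end{equation}
The second inequality holds because $g(C)\not\subset R$.

The map $\gamma$ induces a map $T_bB\otimes\OO_C\to\Nscr$, and $\Nscr$ is generically generated by global sections. By \eqref{eqn:derivative}, the map $\varphi$ induces $\psi\colon\Nscr\to w^*N$. Choose a linear section $V\to T_bB$ of $d\sigma$, and let $E\subset\Nscr$ be the image of $V\otimes\OO_C$. By \eqref{eqn:derivative} again, the composite $V\otimes\OO_C\to E\to w^*N$ is the evaluation map. The sheaf $\Nscr/E$ is generically generated by global sections, so $\deg\Nscr\geq\deg E$. Theorem~\ref{thm:scroll}, together with \eqref{eqn:kappa} and \eqref{eqn:normal}, now gives
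\[
(K_Z+\Delta-\kappa f^*L)\cdot C\geq0 .
\]
This holds for every curve that meets $U$, and in particular for the general member of every covering family of curves on $Z$. By the duality between the pseudo-effective cone and the cone of movable curves \cite[Theorem~0.2]{BDPP}, the class $K_Z+\Delta-\kappa f^*L|_Z$ is pseudo-effective.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main}}
The assertion does not depend on the logarithmic model. Indeed, any two models are dominated by a third. If $(Z'',\Delta'')$ dominates $(Z',\Delta')$, then $K_{Z''}+\Delta''$ is the sum of the pull-back of $K_{Z'}+\Delta'$ and an effective exceptional divisor.

Consider the pairs $(s,Z)$, where $s\in V\setminus\{0\}$ and $Z\subset X$ is a subvariety of positive dimension. They are parametrized by countably many locally closed subsets of finite type of $V\times\operatorname{Hilb}(X)$. We resolve singularities over the generic point of each irreducible component, and we use generic smoothness and Noetherian induction. This divides the parameter spaces into countably many smooth varieties $B_i$, each of which carries a family of logarithmic models, of type (i) or (ii), for the pairs that it parametrizes.

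Let $s\in V\setminus\{0\}$ lie outside the closure of the image of $B_i$ for every $i$ such that $B_i\to V$ is not dominant. This is a very general condition. Put $Y:=\zero(s)$. For every $Z$, the pair $(s,Z)$ then belongs to some $B_i$ that dominates $V$, and Proposition~\ref{prop:family} gives the theorem. \qed

\subsection*{Proof of Corollary~\ref{cor:main}}
Since $\kappa>0$ and $\nu^*L$ is big, the divisor $K_{Z'}+\Delta$ is big. This proves (1) and (2). For (3), we apply Theorem~\ref{thm:main} to the curve $Z=h(C)$, and then we apply the logarithmic Riemann--Hurwitz formula to $C\to Z'$. \qed

\end{document}
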